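\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
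\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\mbo}{\mathbb{O}}
\newcommand{\cl}{\overline{\mathbb{O}}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\D}{\Delta}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\prin}{f_{\mathrm{prin}}}

\title{Transverse slices and isomorphisms of boundary $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent
\textbf{Abstract.} We prove that the boundary exceptional $W$-algebras of type $A$ are isomorphic to principal $W$-algebras, as was conjectured. More generally we prove a row removal rule and a level-rank duality for boundary $W$-algebras of every classical type and every nilpotent orbit, and we show that in type $A$ there are no other nontrivial coincidences. The main tool is the transverse slice of a vertex algebra at a point of its associated variety.

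\section{Introduction}

Affine $W$-algebras built from different Lie algebras sometimes have the same simple quotient. Such a coincidence reduces the representation theory of a complicated vertex algebra to that of a familiar one. In the 4d/2d correspondence it reflects the existence of several constructions of one Argyres-Douglas theory \cite{XY, BMSSS}. In this article we study these coincidences at boundary admissible levels.

Let $\g$ be a simple Lie algebra, and let $u \geq 2$ be coprime to its dual Coxeter number $h^\vee$ and to its lacing number. At the boundary level $k = -h^\vee + h^\vee/u$, the associated variety of the simple affine vertex algebra $L_k(\g)$ is the closure of a nilpotent orbit $\mbo_u$ \cite{A15a}. For $f \in \cl_u$ we write $\B_u(\g, f)$ for the simple $W$-algebra $W_k(\g, f)$, and in classical types we also replace $f$ by its Jordan type. When $f \in \mbo_u$ this algebra is called \emph{exceptional}, and is lisse and rational \cite{A15a, AE, McRae}.

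Arakawa, Alarcon Blatt, van Ekeren and Yan proved in \cite[Theorem 1.1]{ABEY} that, for $0 < s < u$ coprime to $u$, the exceptional algebras $\B_u(\sll_{mu+s}, [u^m, s])$ and $\B_u(\sll_s, [s])$ have the same modular data, and that their irreducible modules have the same $q$-characters. As they point out, these invariants do not determine a vertex algebra. That the two algebras are isomorphic was conjectured in \cite[Conjecture 8.11]{AEM} and \cite{XY}. We prove this conjecture as a case of the following theorem.

Let $\g(n)$ stand for one of the series $\sll_n$, $\so_n$, $\spp_n$, and let $\g^\dagger(n)$ stand for $\sll_n$, $\spp_n$, $\so_n$ respectively. The condition on $u$ is that it be coprime to $n$, to $2(n-2)$, or to $2(n+2)$ respectively. The $W$-algebra of the zero Lie algebra is $\C$.

\begin{thm}\label{thm:main}
Let $\mu = [\mu_1, \ldots, \mu_\ell]$, with $1 \leq \mu_i \leq u$, be the Jordan type of a nilpotent element of $\g(n)$, and let $\mu^c$ be the partition with parts $u - \mu_i$. There are isomorphisms of conformal vertex algebras
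\begin{enumerate}
\item $\B_u(\g(n+mu), [u^m, \mu]) \cong \B_u(\g(n), \mu)$ for all $m \geq 0$ \textup{(}with $m$ even for $\spp_n$\textup{)},
\item $\B_u(\g(n), \mu) \cong \B_u(\g^\dagger(\ell u - n), \mu^c)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:principal}
Every boundary exceptional $W$-algebra of classical type is a principal $W$-algebra. Precisely, let $n = mu+s$ with $0 \leq s < u$, and let $f \in \mbo_u$. Then
\begin{gather*}
\B_u(\sll_n, f) \cong \B_u(\sll_s, \prin), \qquad \B_u(\so_n, f) \cong \B_u(\so_s, \prin), \\
\B_u(\spp_n, f) \cong \B_u(\so_{u-s}, \prin).
\end{gather*}
\end{cor}

In particular the categories of modules are equivalent as modular tensor categories. In type $A$ we show that Theorem \ref{thm:main} is the complete answer. By part (1) it suffices to consider partitions with all parts less than $u$.

\begin{thm}\label{thm:converse}
Let $\gcd(n,u) = \gcd(n',u') = 1$, and let $\mu$ and $\mu'$ be partitions of $n$ and $n'$ with all parts less than $u$ and $u'$ respectively. Then $\B_u(\sll_n, \mu) = \C$ if and only if $\mu = [1]$ or $\mu = [u-1]$. In all other cases, $\B_u(\sll_n, \mu)$ and $\B_{u'}(\sll_{n'}, \mu')$ are isomorphic as vertex algebras if and only if $u' = u$ and $\mu' \in \{\mu, \mu^c\}$.
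\end{thm}

Several cases of Theorem \ref{thm:main} were known. Part (1) for $\mu = [1^n]$ is a collapsing level theorem of Arakawa, van Ekeren and Moreau \cite{AEM}. An infinite family in type $D$ is treated in \cite[Section 3.2]{ABEY} using extensions of Virasoro minimal models, and other isomorphisms of exceptional $W$-algebras appear in \cite{vEN}. For principal nilpotent elements of type $A$, part (2) is the usual level-rank duality; see \cite{Linshaw}. For arbitrary $\mu$ in type $A$ it was predicted by Beem, Martone, Sacchi, Singh and Stedman \cite{BMSSS}, who suggested that it should follow from the case $\mu = [1^n]$.

A natural way to pass from $[1^n]$ to general $\mu$ is to apply a second Drinfeld-Sokolov reduction. One then has to identify the iterated reduction, which is a problem in its own right \cite{CFLN, GJ}. We avoid it by showing that an isomorphism of $W$-algebras propagates to the nilpotent points of the associated variety. Recall that the associated variety of the universal $W$-algebra $W^k(\g,f)$ is the Slodowy slice $S_f$.

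\begin{thm}\label{thm:transport}
Let $\g, \g'$ be semisimple Lie algebras and $k, k'$ noncritical levels. Let $A$ be a vertex algebra which is a quotient of both $W^k(\g, f)$ and $W^{k'}(\g', f')$. Let $x$ be a point of the associated variety of $A$ whose images $y \in S_f$ and $y' \in S_{f'}$ are nilpotent. Then $W_k(\g, y) \cong W_{k'}(\g', y')$ as conformal vertex algebras.
\end{thm}

Neither admissibility nor any condition on the type is needed here, and in Section \ref{subsec:exc} we give examples in types $E$ and $F$. To prove the theorem we complete $A$ at $x$, split off a $\beta\gamma$ system, and recover $W_k(\g,y)$ from the remaining factor. The model for this is Losev's decomposition theorem for finite $W$-algebras \cite{Losev}. An affine decomposition theorem for minimal nilpotent elements of type $A$, using localisation, was recently proved by Juillard \cite{Juillard}; see also the deformation theory of Butson and Nair \cite{BN}. Our isomorphisms are not explicit, and we do not prove an analogue of Theorem \ref{thm:converse} outside type $A$.

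\section{Background and notation}

\subsection{Associated varieties and free fields}

For a vertex superalgebra $A$ let $R_A = A/C_2(A)$. A \emph{point} of $A$ is a homomorphism of superalgebras $R_A \to \C$, which we view as a linear form on $A$. The points form the associated variety $X_A$. We call a vertex algebra $A$ \emph{conical} if it is finitely strongly generated and $\frac12\Z_{\geq 0}$-graded with $A_0 = \C\vac$. The projection onto $A_0$ is then a point, the \emph{vertex}.

Let $U$ be a finite dimensional superspace with an even super skew-symmetric form $\langle\cdot,\cdot\rangle$, possibly degenerate. We write $M(U)$ for the vertex superalgebra freely generated by $U$ with $[a_\la b] = \langle a,b\rangle\vac$. It is graded with $U$ in weight $1/2$.

\subsection{Affine $W$-algebras}\label{subsec:W}

Let $\g$ be semisimple, and identify $\g^*$ with $\g$ by the normalised invariant form $(\cdot|\cdot)$. A level $k$ is an invariant form on $\g$, always assumed noncritical on each simple factor. Let $\{e,h,f\}$ be an $\sll_2$-triple and $\g = \bigoplus \g_j$ the grading by $\ad(h/2)$. Put $\n = \g_{>0}$ and $S_f = f + \g^e$, and let $\g^\natural$ be the centraliser of the triple. The BRST complex of \cite{KRW} is
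\[
C = V^k(\g) \otimes M(\g_{1/2}) \otimes M(\Pi\n \oplus \Pi\n^*),
\]
where $\Pi$ denotes change of parity. The second factor has generators $\Phi_a$ with $\langle\Phi_a,\Phi_b\rangle = -(f|[a,b])$, and we set $\Phi_a = 0$ for $a \in \g_{\geq 1}$. The third factor has dual odd generators $\varphi_i$, $\varphi^i$ attached to a basis $\{a_i\}$ of $\n$. The differential is $d = Q_{(0)}$, where
\begin{equation}\label{eq:Q}
Q = \sum_i \tilde a_i \varphi^i + (\text{terms cubic in the odd generators}), \qquad \tilde a = a - (f|a)\vac + \Phi_a .
\end{equation}
The cohomology is $W^k(\g,f)$, and its simple quotient is $W_k(\g,f)$. Unless stated otherwise they carry the conformal vector of the Dynkin grading. We use the following facts.

\begin{itemize}
\item[(W1)] $W = W^k(\g,f)$ is realised as a subalgebra of $\ker d \subset C$. It is conical, freely generated by fields of weight $1+j$ indexed by bases of the spaces $\g^f_{-j}$, $j \geq 0$. Consider the map $R_C \to \C[S_f]$ which sends $a \in \g$ to $(a|\cdot)$ and the other generators to $0$. Its composite with $R_W \to R_C$ is an isomorphism, and the vertex of $W$ is $f$ \cite{KW04, DSK}.

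\item[(W2)] The weight one generators are currents for $\g^\natural$, of level
\[
k^\natural(a,b) = k(a,b) + \tfrac12\big(\tr_{\g} - \tr_{\g_0} - \tr_{\g_{1/2}}\big)(\ad a \ad b).
\]
The current of $a \in \g^\natural$ gives the function $(a|\cdot)$ on $S_f$ \cite{KW04}.

\item[(W3)] $W_k(\g,f)$ is self-dual. That is, $L_1$ kills its weight one space and it has a nondegenerate invariant bilinear form \cite[Proposition 4.2]{AEM}, \cite{KMP}.
\end{itemize}

\subsection{Boundary levels}

We call $u \geq 2$ a \emph{boundary denominator} for $\g$ if it is coprime to the dual Coxeter number and the lacing number of each simple factor. The corresponding level is $k = \frac{1-u}{2u}\kappa_\g$, where $\kappa_\g$ is the Killing form. Let $H_f(L_k(\g))$ be the Drinfeld-Sokolov reduction of $L_k(\g)$. By \cite{A15a} it is a quotient of $W^k(\g,f)$, and
\begin{equation}\label{eq:variety}
X_{L_k(\g)} = \cl_u = \{y \in \g \mid (\ad y)^{2u} = 0\}, \qquad X_{H_f(L_k(\g))} = S_f \cap \cl_u .
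\end{equation}
In classical types $\cl_u$ consists of the matrices $y \in \g$ with $y^u = 0$.

Let $V_i$ be the irreducible $\sll_2$-module of dimension $i$, and let $\fa \subset \g^\natural$ be reductive. For an $\sll_2 \times \fa$-module $E = \bigoplus V_i \otimes M_i$ put
\[
\Theta(E) = \sum_i (t^{i-u} - t^{u-i}) \ch M_i .
\]
We write $\PE[\sum c_{r,\alpha} q^r e^\alpha] = \prod (1-q^r e^\alpha)^{-c_{r,\alpha}}$. For $f \in \cl_u$ the character formula of Kac and Wakimoto \cite[Formula (11)]{KW17} (the higher cohomology vanishes by \cite{A15a}) says that
\[
\tr_{H_f(L_k(\g))} q^{L_0} e^{z} = \tr_{W^k(\g,f)} q^{L_0} e^z \cdot \prod_{r \geq 1} \det\nolimits_\g\big(1 - q^{ur - \ad h/2} e^{\ad z}\big)
\]
for $z$ in a Cartan subalgebra of $\fa$. Using (W1) and summing geometric series, this becomes
\begin{equation}\label{eq:char}
\ch H_f(L_k(\g)) = \PE\left[ \frac{q^{(u+1)/2}\, \Theta(\g)|_{t = q^{1/2}}}{(1-q)(1-q^u)} \right].
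\end{equation}

\section{General results}

In this section we prove Theorem \ref{thm:transport}. Signs in the super case follow the Koszul rule and are usually left implicit.

\subsection{Completion at a point}

\begin{defn}
A \emph{formal vertex algebra} is a superspace $D$ with an even vector $\vac$, products $a_{(n)}b$ for $n \in \Z$, and a decreasing filtration $F^p$, $p \in \frac12\Z$. We require that $F^p = D$ for $p \leq 0$, that $D = \varprojlim D/F^p$, and that
\begin{itemize}
\item[(F1)] $F^p{}_{(n)} F^q \subset F^{p+q-n-1}$,
\item[(F2)] the vacuum axioms and the Borcherds identity hold,
\item[(F3)] the graded vertex superalgebra $\gr D$ has $\gr^0 D = \C\vac \neq 0$, and is strongly generated by the finite dimensional space $T_D = \gr^{1/2} D$.
\end{itemize}
A \emph{morphism} is an even linear map which preserves $\vac$, the products and the filtration.
\end{defn}

We do not require $a_{(n)}b$ to vanish for large $n$. The sums in the Borcherds identity nevertheless converge: by (F1), the $j$th term lies in $F^{j-c}$ with $c$ independent of $j$ and of the three vectors. The commutator and skew-symmetry formulas follow as usual.

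For $a,b \in T_D$ the grading forces $[a_\la b] = \langle a,b \rangle \vac$ for some form $\langle\cdot,\cdot\rangle$. Hence there is a surjection $M(T_D) \to \gr D$, and we call $D$ \emph{smooth} if it is bijective. By completeness, a morphism $D \to D'$ which is surjective on $T_D$ maps each $F^p$ onto $F^p$. We call such a morphism a \emph{quotient}. If it is bijective on $T_D$ and $D'$ is smooth, then it is bijective on $\gr D$, and so is an isomorphism.

Now let $A$ be a finitely strongly generated vertex superalgebra, $x$ a point of $A$, and $\fm = \ker x$. Let $F^pA$ be the span of the monomials
\begin{equation}\label{eq:monomial}
a^1_{(-n_1-1)} \cdots a^r_{(-n_r-1)}\vac, \qquad a^i \in \fm, \quad n_i \geq 0, \quad r \geq 0,
\end{equation}
whose \emph{order} $\sum (n_i + \frac12)$ is at least $p$. Put $\widehat A_x = \varprojlim A/F^pA$.

\begin{lemma}\label{lem:completion}
The space $\widehat A_x$ is a formal vertex algebra. Its space $T$ is the cotangent space of $\operatorname{Spec} R_A$ at $x$, with the form $\langle a,b\rangle = x(a_{(0)}b)$. If $A = V^k(\g) \otimes M(U)$ then $\widehat A_x$ is smooth.
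\end{lemma}

\begin{proof}
We claim that $a_{(n)}v \in F^{q-n-1/2}$ whenever $a \in \fm$ and $v$ is a monomial of order $q$. For $n<0$ this is the definition. For $n \geq 0$ we use induction on the length of $v$ and the formula
\[
[a_{(n)}, b_{(-m-1)}] = \sum_{j=0}^n \binom nj (a_{(j)}b)_{(n-m-1-j)} .
\]
The right side should raise the order by at least $m-n$. Write $a_{(j)}b = c_j\vac + b_j$ with $b_j \in \fm$. By induction the mode of $b_j$ raises the order by at least $m-n+j+\frac12$. The scalar $c_j$ contributes only if $m-n = -j \leq 0$. This proves the claim.

Property (F1) follows by induction on the length of the first argument, using the formula for the modes of $a_{(-m-1)}v$. The products therefore extend continuously to $\widehat A_x$, where (F2) holds by uniform convergence. We have $F^{1/2}A = \fm$ and $F^1A = \fm_{(-1)}\fm + C_2(A)$. This gives (F3) and the description of $T$.

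Let $A = V^k(\g) \otimes M(U)$, and let $E$ be the space of vectors $a - x(a)\vac$ with $a \in \g \oplus U$. Define $F'$ as we defined $F$, but with all $a^i \in E$. Since $E_{(j)}E \subset E + \C\vac$ for $j \geq 0$, the argument above proves (F1) for $F'$. Also $F'^{1/2} = \fm$, so $F' = F$. For $a,b \in E$ and $m,n \geq 0$, the commutator $[a_{(-m-1)}, b_{(-n-1)}]$ equals $c_{(-m-n-2)}$ for some $c \in E$, and this has larger order than the product. So $F^pA$ is spanned by the ordered monomials of order at least $p$. These are linearly independent by the PBW theorem, which proves smoothness.
\end{proof}

A homomorphism $\phi : A \to A'$ induces a morphism $\widehat A_{x \circ \phi} \to \widehat A'_x$, which is a quotient if $\phi$ is surjective.

If $A$ is conical we write $\widehat A$ for its completion at the vertex. In this case $F^pA$ is graded, has finite codimension, and lies in $A_{\geq p}$. Hence $\widehat A = \prod_\D A_\D$.

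\subsection{A Darboux theorem}

Let $D$ be a formal vertex algebra, $G = \gr D$, and $U \subset T_D$ a nondegenerate subsuperspace. We have $M(T_D) = M(U) \otimes M(U^\perp)$, and $M(U)$ is the irreducible Fock module for the modes of $U$. Therefore
\[
G = M(U) \otimes G',
\]
where $G'$ is the subalgebra generated by $U^\perp$, and is also the commutant of $U$.

We need the exactness of the variational complex (cf.\ \cite{BDK}). Let $\widetilde\Omega^r$ be the space of skew-symmetric maps $U^{\otimes r} \to G[\la_1,\ldots,\la_r]$, with the differential
\[
(\delta c)(a_0,\ldots,a_r) = \sum_i (-1)^i [a_i{}_{\la_i}\, c(a_0,\ldots,\widehat{a_i},\ldots,a_r)],
\]
and let $\Omega^r = \widetilde\Omega^r / (\partial + \sum \la_i)\widetilde\Omega^r$. Then $\Omega^0 = G/\partial G$ and $\Omega^1 = \operatorname{Hom}(U,G)$, while $\Omega^2$ is the space of skew-symmetric $\la$-brackets $U \otimes U \to G[\la]$. We have
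\[
(\delta g)(a) = -g_{(0)}a, \qquad (\delta\psi)_\la(a,b) = [a_\la \psi(b)] + [\psi(a)_\la b].
\]
An element $\beta \in \Omega^2$ is closed if and only if
\begin{equation}\label{eq:jacobi}
[a_{\la} \beta_{\la'}(b,c)] - [b_{\la'} \beta_\la(a,c)] = [\beta_\la(a,b)_{\la+\la'} c].
\end{equation}

\begin{lemma}\label{lem:exact}
For $r \geq 1$ every closed element of $\Omega^r$ has a primitive. This primitive can be chosen linearly, homogeneously, and equivariantly for all derivations of $G$ which preserve $U$.
\end{lemma}

\begin{proof}
Let $\{e_i\}$ and $\{e^i\}$ be dual bases of $U$. View $G$ as the space of polynomials in the variables $x_{i,n} = \partial^n e^i$ with coefficients in $G'$. Then $[e_i{}_\la\,\cdot\,] = \sum_n \la^n\, \partial/\partial x_{i,n}$. So $\widetilde\Omega$ is the polynomial de Rham complex in these variables, with $dx_{i,n}$ corresponding to the cochain $e_j \mapsto \delta_{ij}\la^n$. The operator $\partial + \sum\la_i$ acts by $x_{i,n} \mapsto x_{i,n+1}$, by $dx_{i,n} \mapsto dx_{i,n+1}$, and by translation on $G'$.

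Contraction $K$ with the Euler vector field commutes with this operator, so it descends to $\Omega$. The operator $N = \delta K + K\delta$ is the total degree in the $x_{i,n}$ and $dx_{i,n}$, and is invertible for $r \geq 1$. Thus $KN^{-1}c$ is a primitive of a closed element $c$. A derivation preserving $U$ preserves $G'$ and acts linearly on the variables, so it commutes with $K$ and $N$ in the graded sense.
\end{proof}

A \emph{free lift} of $U$ is an even linear map $\iota : U \to F^{1/2}$ which lifts the inclusion $U \subset T_D$ and satisfies $\iota(a)_{(n)}\iota(b) = \delta_{n,0}\langle a,b\rangle\vac$ for all $n \geq 0$. Its \emph{commutant} is
\[
Z = \{z \in D \mid \iota(a)_{(n)}z = 0 \text{ for all } a \in U,\ n \geq 0\}.
\]

\begin{prop}\label{prop:darboux}
Let $U \subset T_D$ be nondegenerate.
\begin{enumerate}
\item A free lift $\iota$ exists. Suppose that $d$ is an odd derivation of $D$ which preserves the filtration and has $d^2=0$, and that $U$ is an acyclic subcomplex for the induced map $\bar d$. Then we can arrange that $d\iota = \iota\bar d$.
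\item The commutant $Z$ of a free lift is a formal vertex algebra with $\gr Z = G'$. The creation modes of $\iota(U)$ give an isomorphism of filtered spaces $\prod_p M(U)_p \otimes Z \cong D$.
\item If $U$ is complementary to the radical of $T_D$, then up to isomorphism $Z$ depends on neither $U$ nor $\iota$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For any lift $\iota$ put $E_n(a,b) = \iota(a)_{(n)}\iota(b) - \delta_{n,0}\langle a,b\rangle\vac$. Say that $\iota$ is \emph{correct to order $r$} if $E_n$ takes values in $F^{r-n}$ for all $n \geq 0$. Every lift is correct to order $1/2$.

Suppose that $\iota$ is correct to order $r$. Let $\bar E_n$ be the class of $E_n$ in $G_{r-n}$, and put $\beta_\la = \sum \la^n \bar E_n/n!$. This is a polynomial, since $G$ vanishes in negative degrees. The leading term of the skew-symmetry formula in $D$ shows that $\beta \in \Omega^2$. The leading term of the commutator formula for $[\iota(a)_{(m)}, \iota(b)_{(n)}]\iota(c)$, with $m,n \geq 0$, is \eqref{eq:jacobi}. By Lemma \ref{lem:exact} we have $\beta = \delta\psi$ for some $\psi : U \to G_{r+1/2}$.

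Lift $\psi$ to $\tilde\psi : U \to F^{r+1/2}$. Since $\tilde\psi(a)_{(n)}\tilde\psi(b) \in F^{2r-n}$, the lift $\iota - \tilde\psi$ is correct to order $r + \frac12$. The successive lifts converge to a free lift.

For the second statement write $U = U_0 \oplus \bar d U_0$, with $\bar d$ injective on $U_0$. Any map of complexes $U \to G_p$ lifts to a map of complexes $U \to F^p$: lift it on $U_0$ and extend using $d$. So we may start with $d\iota = \iota\bar d$. Then $\beta$ is $\bar d$-invariant, hence so is $\psi$, and we may choose $\tilde\psi$ to be a map of complexes.

(2) By the commutator formula $Z$ is a closed subalgebra, and clearly $\gr Z \subset G'$. The modes of $\iota(U)$ can be arranged into mutually supercommuting canonical pairs $(X_j, Y_j)$ with $[Y_j,X_j] = 1$. Here the creation mode $X_j$ raises the filtration by some $w_j > 0$, and the annihilation mode $Y_j$ lowers it by at most $w_j$. Only finitely many $w_j$ lie below any given bound. Put
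\[
P = \prod_j \sum_{i \geq 0} \frac{(-1)^i}{i!} X_j^i Y_j^i ,
\]
expanded with the $X_j$ on the left. The term with multi-index $(i_j)$ preserves the filtration and has image in $F^{\sum i_j w_j}$. So $P$ converges and preserves the filtration. We have $Y_jP = 0$ for all $j$, and $P$ induces the identity on $G'$. Hence $\gr Z = G'$. The map in the statement is then bijective on associated graded spaces, and so is an isomorphism.

(3) For even $g \in F^1$ the derivation $g_{(0)}$ preserves the filtration. Each $D/F^p$ is finite dimensional, so $\exp g_{(0)}$ is an automorphism of $D$. Let $(U,\iota)$ and $(U',\iota')$ be two choices. We find an automorphism carrying $\iota(U)$ to $\iota'(U')$.

The space $U'$ is the graph of a map $\psi$ from $U$ to the radical. The radical is central in $G$, so $\psi$ is closed. Thus $\psi = \bar g_{(0)}|_U$ for some $\bar g \in G_1$, and $\bar g_{(0)}$ kills the radical. After applying $\exp g_{(0)}$, for a lift $g$ of $\bar g$, we may assume $U = U'$.

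Now suppose that $\iota' - \iota$ takes values in $F^r$, where $r \geq 1$. Both lifts are free, so the leading term $\psi : U \to G_r$ of the difference is closed. Thus $\psi = \bar g_{(0)}|_U$ with $g \in F^{r+1/2}$, and $\exp(g_{(0)})\iota \equiv \iota'$ modulo $F^{r+1/2}$. As $g_{(0)}$ raises the filtration by $r - \frac12$, the composite of these automorphisms converges.
\end{proof}

\begin{defn}
The \emph{slice} $\Sl(D)$ is the commutant in Proposition \ref{prop:darboux}(3).
\end{defn}

\begin{lemma}\label{lem:slice}
If $Z$ is the commutant of any free lift in $D$, then $\Sl(Z) \cong \Sl(D)$. If $D'$ is a quotient of $D$, then $\Sl(D')$ is a quotient of $\Sl(D)$.
\end{lemma}

\begin{proof}
Let $Z$ be the commutant of $\iota(U)$. Choose a free lift in $Z$ of a complement to the radical of $T_Z = U^\perp$. Together with $\iota$ it is a free lift of a complement to the radical of $T_D$. This proves the first claim.

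For the second, the surjection $T_D \to T_{D'}$ preserves forms. It therefore maps the radical onto the radical, and a complement isomorphically onto a complement. A free lift maps to a free lift, and the resulting morphism of commutants is surjective on $T$.
\end{proof}

\subsection{Slices of $W$-algebras}

\begin{prop}\label{prop:Wslice}
Let $W = W^k(\g,f)$ and $V = V^k(\g)$. For every $y \in S_f$ we have $\Sl(\widehat W_y) \cong \Sl(\widehat V_y)$. If $y$ is nilpotent, then both are isomorphic to the completion of $W^k(\g,y)$ at its vertex.
\end{prop}

\begin{proof}
Let $x$ be the point of the BRST complex $C$ which equals $(y|\cdot)$ on $\g$ and vanishes on the other generators. By (W1) it restricts to the point $y$ of $W$. The completion $D = \widehat C_x$ is smooth, with
\[
T_D = \g \oplus \g_{1/2} \oplus \Pi\n \oplus \Pi\n^*.
\]
The form on $\g$ is $(y|[a,b])$. By Lemma \ref{lem:slice} it suffices to identify both $\widehat V_y$ and $\widehat W_y$ with commutants of free lifts in $D$.

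The generators $\Phi_a$, $\varphi_i$, $\varphi^i$ give a free lift of the last three summands. The morphism $\widehat V_y \to D$ lands in its commutant, which is smooth, and is bijective on $T$. So it is an isomorphism onto this commutant.

We turn to $\widehat W_y$. Since $\g^e \subset \g_{\geq 0}$, we have $x(\tilde a) = 0$ for $a \in \n$. Thus $Q \in F^1$ by \eqref{eq:Q}, and $d$ extends to $D$ and preserves the filtration. On $T_D$ it induces
\[
\bar d\varphi_i = \tilde a_i, \qquad \bar d v = \sum_i \langle \tilde a_i, v\rangle \varphi^i \quad (v \text{ even}), \qquad \bar d \varphi^i = 0 .
\]
Let $L \subset T_D$ be the span of the $\tilde a_i$. It is isotropic, because $\bar d^2 = 0$. If $\tilde a$ lies in the radical of $T_D$, then $[y,a] = 0$, so $\ad f$ kills the lowest degree component of $a$. Since $\ad f$ is injective on $\n$, this forces $a = 0$.

We can therefore choose an even subspace $L'$, of dimension $\dim\n$, which is paired perfectly with $L$. The subspace
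\[
U = L \oplus L' \oplus \Pi\n \oplus \Pi\n^*
\]
is nondegenerate. It is an acyclic subcomplex, since $\bar d$ maps $\Pi\n$ isomorphically to $L$ and $L'$ isomorphically to $\Pi\n^*$. The space $U^\perp$ is purely even, of dimension
\[
\dim\g + \dim\g_{1/2} - 2\dim\n = \dim\g_0 + \dim\g_{1/2} = \dim S_f .
\]

Choose a free lift of $U$ with $d\iota = \iota\bar d$, and let $Z$ be its commutant. Then $Z$ is stable under $d$. It is purely even, because $\gr Z = M(U^\perp)$. Hence $d$ vanishes on $Z$. In the decomposition $D = \prod_p M(U)_p \otimes Z$ we thus have $d = \bar d \otimes 1$. The complex $M(U)$ is the symmetric algebra of the acyclic complex $\C[\partial] \otimes U$, so $M(U)_p$ is acyclic for $p>0$. Therefore
\[
\ker d = Z \oplus \im d .
\]
Here $Z$ is a subalgebra of $\ker d$ and $\im d$ is an ideal, so the projection $\ker d \to Z$ preserves products. It preserves filtrations by Proposition \ref{prop:darboux}(2). Composing it with $\widehat W_y \to \ker d$ gives a morphism $\widehat W_y \to Z$.

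On cotangent spaces this morphism is $T_{\widehat W_y} \to \ker\bar d / \im\bar d = U^\perp$. The restriction map $T_D \to T_y^*S_f$ kills $\im\bar d$, and by (W1) its composite with $T_{\widehat W_y} \to T_D$ is bijective. So $T_{\widehat W_y} \to U^\perp$ is injective, and it is bijective by the dimension count. Since $Z$ is smooth, $\widehat W_y \cong Z$.

Finally let $y$ be nilpotent, and apply what we have proved with $f$ replaced by $y$. The point $y \in S_y$ is the vertex of $W^k(\g,y)$. All generators have weight at least $1$, so the form on the cotangent space at the vertex is zero. The completion at the vertex is therefore its own slice.
\end{proof}

\subsection{Recovering a vertex algebra from its completion}

The next argument uses conjugacy of maximal tori, in the way that it is used to compare conical structures on symplectic singularities (cf.\ \cite{NO}).

\begin{prop}\label{prop:decomplete}
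Let $A$ and $A'$ be conical vertex algebras with $\widehat A \cong \widehat{A'}$. Then there is an isomorphism $A \cong A'$ under which the two grading operators commute.
\end{prop}

\begin{proof}
Identify both completions with $D$. For $t \in \C^\times$ let $\tau(t)$ act on $A_\D$ by $t^{2\D}$, and define $\tau'(t)$ similarly. These extend to filtered linear automorphisms $g$ of $D$ which fix $\vac$ and satisfy
\begin{equation}\label{eq:scale}
g(a_{(n)}b) = t^{-2n-2} (ga)_{(n)}(gb).
\end{equation}
For $p \geq 1$ let $\Gamma_p \subset GL(D/F^p) \times \C^\times$ be the subgroup generated by all $(\tau(t),t)$ and $(\tau'(t),t)$. It is generated by two tori, so it is closed and connected. The map $\Gamma_{p+1/2} \to \Gamma_p$ is surjective. An element of its kernel $K_p$ comes from an automorphism of $D$ which is trivial on $T_D$, and hence on $\gr D$. So $K_p$ is unipotent.

We construct compatible elements $g_p \in \Gamma_p$ such that $\tau$ and $g_p\tau'g_p^{-1}$ lie in a common torus of $\Gamma_p$. For $p=1$ this is possible by conjugacy of maximal tori. Given $g_p$, choose a lift $\tilde g \in \Gamma_{p+1/2}$. The preimage of the common torus is connected and solvable, with unipotent radical $K_p$, and it contains $\tau$ and $\tilde g\tau'\tilde g^{-1}$. Its maximal tori are conjugate under $K_p$. So we obtain $g_{p+1/2}$ by multiplying $\tilde g$ by a suitable element of $K_p$.

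The limit is a pair $(g,t)$ satisfying \eqref{eq:scale}. Replacing $g$ by $\tau(t)^{-1}g$, we get an automorphism $g$ of $D$ such that $\tau$ commutes with $g\tau'g^{-1}$. The eigenspaces of $\tau$ in $D$ are the finite dimensional spaces $A_\D$. Each is stable under $g\tau'g^{-1}$, and embeds in some $D/F^p$, so it is a sum of eigenspaces for $g\tau'g^{-1}$. Thus $A \subset g(A')$, and by symmetry $A = g(A')$.
\end{proof}

For integer gradings, results like the following are due to Moriwaki \cite{Moriwaki}.

\begin{lemma}\label{lem:conformal}
Let $\omega$ and $\omega'$ be conformal vectors of a vertex algebra $A$, each of which makes $A$ conical and self-dual. If $L_0$ and $L_0'$ commute, then $\omega = \omega'$.
\end{lemma}

\begin{proof}
Put $v = \omega' - \omega$, so that $v_{(0)} = 0$. By skew-symmetry
\[
0 = v_{(0)}\omega = \partial\big( (L_0 - 1)v - \tfrac12 \partial L_1 v + \cdots \big).
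\]
A vector killed by $\partial$ is central, so it has weight $0$. Hence the component of $v$ of $L_0$-weight $2$ equals $\partial a$ for some $a \in A_1$. The operator $L_0' - L_0 = v_{(1)}$ commutes with $L_0$, so it equals $(\partial a)_{(1)} = -a_{(0)}$.

The operator $a_{(0)}$ is skew-adjoint for the invariant form. So the spectrum of $L_0' - L_0$ on each eigenspace of $L_0$ is symmetric about $0$. Exchanging the roles of $\omega$ and $\omega'$, the same is true on each eigenspace of $L_0'$. Therefore, if $(\D,\epsilon)$ is a joint eigenvalue of $(L_0, L_0'-L_0)$, then so are $(\D,-\epsilon)$ and $(\D-2\epsilon,\epsilon)$. If some $\epsilon$ were nonzero we could take it positive, and iteration would produce negative weights. So $L_0' = L_0$, and $v = \partial a$.

Finally $L_1' - L_1 = -2a_{(1)}$ kills $A_1$. Thus $a$ is orthogonal to $A_1$, and $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transport}]
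For a purely even formal vertex algebra $D$, let $\rad D$ be the largest two-sided ideal contained in $F^{1/2}$. It is closed. Under a quotient $D \to D'$ the preimage of $F^{1/2}$ is $F^{1/2}$. Hence the preimage of $\rad D'$ is $\rad D$, and $D/\rad D \cong D'/\rad D'$.

Let $D$ be the completion of $W^k(\g,y)$ at its vertex. The operators $\tau(t)$ rescale the products, so they preserve $\rad D$. Thus $\rad D$ is the product of its homogeneous components, and is the closure of the maximal graded ideal of $W^k(\g,y)$. So $D/\rad D$ is the completion of $W_k(\g,y)$.

By Lemma \ref{lem:slice} and Proposition \ref{prop:Wslice}, the slice $S = \Sl(\widehat A_x)$ is a quotient of $D$. It follows that $S/\rad S$ is the completion of $W_k(\g,y)$. For the same reason it is the completion of $W_{k'}(\g',y')$. The theorem now follows from Proposition \ref{prop:decomplete}, Lemma \ref{lem:conformal} and (W3).
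\end{proof}

\section{Results at boundary level}

\subsection{A criterion for isomorphism}

We first obtain a collapsing level from the character formula, and then propagate it with Theorem \ref{thm:transport}. Collapsing levels of this kind are studied in \cite{AEM} by means of asymptotics of characters. For a semisimple subalgebra $\fa \subset \g^\natural$, let $y_\fa$ be the orthogonal projection of $y \in \g$ to $\fa$. We regard $\fa$ as an $\sll_2 \times \fa$-module with trivial action of $\sll_2$.

\begin{prop}\label{prop:criterion}
Let $\fa \subset \g^\natural$ be semisimple or zero, and let $u$ be a boundary denominator for both $\g$ and $\fa$. Suppose that $\Theta(\g) = \Theta(\fa)$. Then $y \mapsto y_\fa$ is an isomorphism $S_f \cap \cl_u(\g) \to \cl_u(\fa)$, and
\[
\B_u(\g,y) \cong \B_u(\fa, y_\fa) \qquad \text{for all } y \in S_f \cap \cl_u(\g).
\]
In particular the exceptional algebras of $\g$ and $\fa$ with denominator $u$ are isomorphic.
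\end{prop}

\begin{proof}
Write $\g = \bigoplus V_i \otimes M_i$. If $M_i \neq 0$ for some $i \geq 2u$, then $t^{i-u}$ occurs in $\Theta(\g)$ but not in $\Theta(\fa)$. So this does not happen, and $f \in \cl_u(\g)$.

Differentiating the hypothesis at $t=1$ gives $\sum (i-u) \ch M_i = (1-u)\ch\fa$. Each $V_i$ contributes exactly one dimension to $\g_0 \oplus \g_{1/2}$. So by (W2) the level of the currents of $\fa$ is
\[
k^\natural(a,b) = \frac{1}{2u}\sum_i (i-u) \tr_{M_i}(ab) = \frac{1-u}{2u}\kappa_\fa(a,b),
\]
which is the boundary level of $\fa$.

The subalgebra of $A = H_f(L_k(\g))$ generated by these currents is a nonzero graded quotient of $V^{k^\natural}(\fa)$, so it surjects onto $L_{k^\natural}(\fa)$. By \eqref{eq:char}, applied to $(\g,f)$ and to $(\fa,0)$, the algebras $A$ and $L_{k^\natural}(\fa)$ have the same character. Hence $A \cong L_{k^\natural}(\fa)$. By \eqref{eq:variety} and (W2), the induced isomorphism of associated varieties is $y \mapsto y_\fa$. (Rescaling the form on a simple factor of $\fa$ does not affect nilpotent orbits.) Now apply Theorem \ref{thm:transport} to $A$, which is a quotient of both $W^k(\g,f)$ and $W^{k^\natural}(\fa,0)$.

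For the last claim, $S_f \cap \mbo_u(\g)$ is nonempty, by transversality of $S_f$, and is open in $X_A$. Since $X_A \cong \cl_u(\fa)$ is irreducible, this set meets the preimage of $\mbo_u(\fa)$.
\end{proof}

\subsection{Classical types}

The invariant $\Theta$ kills $V_u$ and $V_i \oplus V_{2u-i}$. The Clebsch-Gordan rule therefore gives
\begin{equation}\label{eq:cgA}
\Theta(V_u) = \Theta(V_u \otimes V_u) = 0, \qquad \Theta(V_{u-1} \otimes V_{u-1}) = \Theta(V_1).
\end{equation}
Now let $u$ be odd. Recall that $S^2V_i = V_{2i-1} \oplus V_{2i-5} \oplus \cdots$ and $\Lambda^2V_i = V_{2i-3} \oplus V_{2i-7} \oplus \cdots$. In the same way we get
\begin{equation}\label{eq:cgB}
\Theta(S^2V_u) = \Theta(\Lambda^2V_u) = \Theta(S^2V_{u-1}) = 0, \qquad \Theta(\Lambda^2V_{u-1}) = \Theta(V_1).
\end{equation}
For such $u$ the module $V_u$ is orthogonal and $V_{u-1}$ is symplectic. The two orbits attached to a very even partition are exchanged by an automorphism, so they give the same $W$-algebra.

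\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\fa = \g(n)$, with natural module $E_0$. The condition on $u$ is unchanged when $n$ is shifted by a multiple of $u$. It is also unchanged when $\g(n)$ is replaced by $\g^\dagger(n')$ with $n' \equiv -n \pmod u$. It excludes $\so_2$, so all the Lie algebras below are semisimple or zero.

(1) Let $\g = \g(n+mu)$ act on $E = E_0 \oplus V_u^{\oplus m}$, and let $f$ be the resulting nilpotent element of type $[u^m,1^n]$. The $\sll_2 \times \fa$-module $\g/\fa$ is a sum of modules $V \otimes M$. Here $V$ is $V_u$ or $V_u \otimes V_u$ in type $A$, and is $V_u$, $S^2V_u$ or $\Lambda^2V_u$ in the other types. So $\Theta(\g) = \Theta(\fa)$ by \eqref{eq:cgA} and \eqref{eq:cgB}.

If $a \in \fa$ has type $\mu$, then $y = f + a$ lies in $S_f \cap \cl_u$ and has type $[u^m,\mu]$. Since $y_\fa = a$, Proposition \ref{prop:criterion} gives the result.

(2) Put $r = u-1$. Let $\g = \g^\dagger(nr)$ act on $E = V_r \otimes E_0$, and let $f$ be the resulting nilpotent element of type $[r^n]$. Then $\g^\natural = \fa$. In type $A$ we have $\g \oplus \C = V_r \otimes V_r \otimes \mathfrak{gl}(E_0)$. In the other types $\g$ is one of
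\begin{align*}
S^2E &= (S^2V_r \otimes S^2E_0) \oplus (\Lambda^2V_r \otimes \Lambda^2E_0) && (\fa = \so_n), \\
\Lambda^2E &= (S^2V_r \otimes \Lambda^2E_0) \oplus (\Lambda^2V_r \otimes S^2E_0) && (\fa = \spp_n).
\end{align*}
In every case $\Theta(\g) = \Theta(\fa)$. Let $a \in \fa$ have type $\mu$. By Proposition \ref{prop:criterion} there is $y \in S_f$ with $y^u = 0$ and $y_\fa = a$, and $\B_u(\g,y) \cong \B_u(\fa,a)$. We compute the Jordan type of $y$.

Identify $E_0$ with the highest weight space of $E$, so that $E = \bigoplus_{i<r} f^iE_0$. We have $y = f + a + y_+$, where $y_+$ raises weights. By induction on $i$,
\[
y^iv \equiv f^iv + i f^{i-1}av \mod{\textstyle\bigoplus_{j \leq i-2} f^jE_0} \qquad (v \in E_0).
\]
So $E = \bigoplus_{i<r} y^iE_0$, and $y^rv \equiv r y^{r-1}av$ modulo $\bigoplus_{j \leq r-2} y^jE_0$. Letting $t$ act as $y$, we obtain
\[
E \cong E_0[t]/P(t)E_0[t], \qquad P(t) = t^r - ra\,t^{r-1} + \cdots \in \operatorname{End}(E_0)[t].
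\]
Since $y^u = 0$, we have $t^u = P(t)R(t)$ for some matrix polynomial $R$. Comparing the two highest coefficients gives $R = t + ra$. The Smith normal form of $R$ has entries $t^{\mu_1},\ldots,t^{\mu_\ell}$ and $n-\ell$ entries $1$. Hence that of $P = t^uR^{-1}$ has entries $t^{u-\mu_i}$ and $n-\ell$ entries $t^u$. Thus $y$ has type $[u^{n-\ell},\mu^c]$.

We finish by removing $n-\ell$ rows using part (1). If $\g$ is symplectic this requires $n - \ell$ to be even. In that case $\mu$ is orthogonal, so it has an even number of even parts, and $n-\ell = \sum(\mu_i - 1)$ is indeed even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:principal}]
The orbit $\mbo_u$ is the largest one whose parts are all at most $u$. For $\sll_n$ it is $[u^m,s]$. For $\so_n$ it is $[u^m,s]$ if $s$ is odd or zero, and $[u^m,s-1,1]$ otherwise. In these cases we apply Theorem \ref{thm:main}(1).

For $\spp_n$ it is $[u^m,s]$ if $s$ is even, and $[u^{m-1},u-1,s+1]$ if $s$ is odd. Let $s>0$. Removing the rows of length $u$ and taking complements gives $[u-s]$ or $[u-s-1,1]$ respectively. This is the principal orbit of $\so_{u-s}$. If $s=0$, both algebras are $\C$ by Theorem \ref{thm:main}(1).
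\end{proof}

\begin{rem}
In \cite{ABEY} the algebra $\B_u(\sll_n,[u^m,s])$ carries the conformal vector of an even good grading. This differs from ours by the derivative of a vector of weight one. A principal $W$-algebra has no such vectors, so the two conformal vectors agree, and Corollary \ref{cor:principal} implies \cite[Theorem 1.1]{ABEY}.

The restriction to the boundary level is necessary. At level $-n+p/u$, with $p > n$ and $m \geq 1$, the form $k^\natural$ on $\g^\natural \neq 0$ is $(p-n)/u$ times the trace form. The weight one space then survives in the simple quotient.
\end{rem}

\subsection{Examples in exceptional types}\label{subsec:exc}

Let $u = 7$, and let $(\g,\fa)$ be one of $(F_4,A_1)$, $(E_6,A_2)$, $(E_7,C_3)$, $(E_8,F_4)$. Then $\g \supset G_2 \times \fa$, and the complement is the tensor product of the $7$-dimensional $G_2$-module with an $\fa$-module. Take $f$ principal in $G_2$. The adjoint and $7$-dimensional modules of $G_2$ restrict to $V_3 \oplus V_{11}$ and $V_7$, so $\Theta(\g) = \Theta(\fa)$.

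Next let $u = 13$, let $(\g,\fa)$ be $(E_7,A_1)$ or $(E_8,G_2)$, and take $f$ principal in the commuting subalgebra $F_4$. The adjoint and $26$-dimensional modules of $F_4$ restrict to $V_3 \oplus V_{11} \oplus V_{15} \oplus V_{23}$ and $V_9 \oplus V_{17}$. Again $\Theta(\g) = \Theta(\fa)$.

In each of these cases Proposition \ref{prop:criterion} shows that every algebra $\B_u(\fa,a)$ is a boundary $W$-algebra of $\g$. For instance, the exceptional algebra of $E_8$ with denominator $13$ is $\B_{13}(G_2,\prin)$.

\section{Results in type $A$}

Throughout this section $\g = \sll_n$ and $k = -n+n/u$, and $f \in \cl_u$ has Jordan type $\mu$.

\subsection{Simplicity of the reduction}

To use \eqref{eq:char} as an invariant of $\B_u(\g,f)$ we need the following case of a conjecture of Kac, Roan and Wakimoto \cite{KRW}. It is closely related to the irreducibility theorems of \cite{A11, AE}. We give a direct proof.

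\begin{prop}\label{prop:simple}
The vertex algebra $H = H_f(L_k(\g))$ is simple.
\end{prop}

\begin{proof}
The reduction is independent of the choice of good grading, apart from its conformal vector \cite{AKM, GJ}. Let $t_1,t_2,\ldots$ be the sequence $0,1,-1,2,-2,\ldots$. We use the pyramid whose $i$th row occupies the columns $t_1,\ldots,t_{\mu_i}$. It defines an even good grading \cite{EK}, with grading element $x_0$, which we take to be dominant. Up to a common shift, the coordinates of $x_0$ take the value $t_j$ with multiplicity $\mu^T_j$, where $\mu^T$ is the transposed partition.

Suppose that $H$ has a nonzero proper ideal. Its lowest weight $\D$ is positive, and its lowest component contains a finite dimensional simple module $E$ over the Zhu algebra of $H$. That algebra is the finite Drinfeld-Sokolov reduction of the Zhu algebra $U(\g)/I_k$ of $L_k(\g)$ \cite[Theorem 8.1]{A15b}. Under Skryabin's equivalence, $E$ therefore corresponds to a simple $\g$-module whose annihilator $J$ contains $I_k$. The associated variety of $J$ is the closure of the orbit of $f$ \cite[Theorem 3.1]{Premet}.

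By Duflo's theorem and \cite{A16}, $J$ is the annihilator of a highest weight module $L(\la)$ with $\la$ admissible of level $k$. Thus $\la+\rho$ is regular dominant and is conjugate to $\rho - \frac nu\eta$, for some dominant integral $\eta$ with $\eta_1 - \eta_n \leq u$. The conformal weight of $E$ is
\begin{equation}\label{eq:weight}
\D = \frac{u}{2n}\Big( \big|\rho - \tfrac nu \eta\big|^2 - \big|\rho - \tfrac nu x_0\big|^2 \Big).
\end{equation}
For these formulas see \cite{KRW} and \cite[Sections 2.2 and 4.3]{ABEY}.

Shift the coordinates of $\eta$ so that they are integers, and let $m_t$ be the number of them congruent to $t \in \Z/u$. The integral roots of $\la$ are those of a Levi subalgebra with blocks of sizes $m_t$. The maximal ideal $J$ is the annihilator of a simple generalised Verma module induced from a finite dimensional module of such a Levi subalgebra. Its associated variety is thus the closure of the corresponding Richardson orbit. Hence $(m_t)$ is a rearrangement of $\mu^T$, padded with zeros.

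Define $K$ on $\Z/u$ by $K(t) = t(u-t)$ for $0 \leq t \leq u$. It is an increasing function of the distance from $0$ on the circle $\R/u\Z$. We have $2(\rho|\eta) = \sum_{i<j}(\eta_i-\eta_j)$ and $n|\eta|^2 = \sum_{i<j}(\eta_i-\eta_j)^2$. Therefore
\[
\big|\rho - \tfrac nu\eta\big|^2 = |\rho|^2 - \frac{n}{u^2}\CE(m), \qquad \CE(m) = \frac12\sum_{s,t \in \Z/u} m_sm_tK(s-t).
\]
The same formula holds for $x_0$, with the arrangement $m^0$ given by $m^0_{t_j} = \mu^T_j$. This is the rearrangement of $m$ which is nonincreasing in the distance from the point $1/4$. We show that $\CE(m^0) \leq \CE(m)$ by polarisation (cf.\ \cite{BT}).

Let $\sigma$ be a reflection $t \mapsto c-t$ with $c \in \Z$. Let $I$ be the open half circle which is bounded by the fixed points of $\sigma$ and contains $1/4$. Write $m = m^+ + m^-$, with $m^+$ invariant and $m^-$ anti-invariant under $\sigma$. Then
\[
\CE(m) = \CE(m^+) + \sum_{s,t \in I} m^-_s m^-_t \big(K(s-t) - K(s-\sigma t)\big),
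\]
and each difference in brackets is at most $0$. So replacing $m^-_s$ by $|m^-_s|$ for $s \in I$ does not increase $\CE$.

This operation rearranges $m$. If it changes $m$, then it strictly decreases $\sum_t m_t \operatorname{dist}(t,1/4)$. If $m \neq m^0$, there are $s,t$ with $s$ closer to $1/4$ than $t$ and $m_s < m_t$, and the operation with $c = s+t$ does change $m$. So we reach $m^0$ after finitely many steps. Now \eqref{eq:weight} gives $\D = (\CE(m^0) - \CE(m))/2u \leq 0$, a contradiction.
\end{proof}

\subsection{Classification up to isomorphism}

Let $\ft \subset \g^\natural$ be the Cartan subalgebra of matrices which are scalar on each of the $\ell$ Jordan blocks, and let $\epsilon_i$ be the eigenvalue on the $i$th block. The forms $\epsilon_i - \epsilon_j$, for $i \neq j$, make up a root system of type $A_{\ell-1}$ in $\ft^*$. Applying the Clebsch-Gordan rule in \eqref{eq:char}, and using Proposition \ref{prop:simple}, we obtain
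\begin{equation}\label{eq:charA}
\ch \B_u(\g,\mu) = \PE\Big[ \sum_{i,j=1}^\ell \phi^u_{\mu_i,\mu_j} e^{\epsilon_i-\epsilon_j} - \phi^u_{1,1} \Big],
\end{equation}
where for $a \geq b$
\[
\phi^u_{a,b} = \phi^u_{b,a} = \frac{q^{1+(a-b)/2}(1-q^b)(1-q^{u-a})}{(1-q)^2(1-q^u)} .
\]

We use the following observation. For $0 < i,j < u$, the rational function $(1-q^i)(1-q^j)/(1-q^u)$ determines $u$, as the largest order of a root of unity at which it has a pole. It then determines the unordered pair $\{i,j\}$.

\begin{proof}[Proof of Theorem \ref{thm:converse}]
If $\mu' = \mu^c$ and $u'=u$, the algebras are isomorphic by Theorem \ref{thm:main}. All parts of $\mu$ are less than $u$, so by \eqref{eq:charA} the weight one space of $\B_u(\g,\mu)$ is the Lie algebra $\g^\natural$, of rank $\ell-1$. If $\ell = 1$ and $\mu = [s]$, the argument of $\PE$ is
\begin{equation}\label{eq:one}
\phi^u_{s,s} - \phi^u_{1,1} = \frac{q^2(1-q^{s-1})(1-q^{u-s-1})}{(1-q)^2(1-q^u)} .
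\end{equation}
So the algebra is trivial exactly when $\mu = [1]$ or $\mu = [u-1]$.

Suppose now that the two algebras are nontrivial and isomorphic. The only zero-dimensional symplectic leaf of $S_f \cap \cl_u$ is $\{f\}$, so the isomorphism takes vertex to vertex. By Theorem \ref{thm:transport} we may then take it to be conformal. The weight one Lie algebras are isomorphic, so $\mu$ and $\mu'$ have the same number $\ell$ of parts. After composing with exponentials of zero modes of currents, we may assume that the isomorphism identifies the two Cartan subalgebras. The arguments of $\PE$ in \eqref{eq:charA} then agree.

If $\ell=1$, then \eqref{eq:one} and the observation above give $u'=u$ and $\mu' \in \{[s],[u-s]\}$.

Let $\ell \geq 2$. The identification of Cartan subalgebras induces an automorphism of the root system $A_{\ell-1}$, which is a permutation up to sign. After renumbering the parts of $\mu'$ we therefore have $\phi^u_{\mu_i,\mu_j} = \phi^{u'}_{\mu'_i,\mu'_j}$ for all $i \neq j$. Comparing leading exponents gives $|\mu_i-\mu_j| = |\mu'_i-\mu'_j|$, and the observation gives $u'=u$. It follows that there are a constant $c$ and a fixed sign such that $\mu'_i = c \pm \mu_i$ for all $i$. Replacing $\mu'$ by its complement if necessary, we may assume that $\mu'_i = c+\mu_i$.

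If $c=0$ then $\mu'=\mu$. Suppose that $c \neq 0$. For $i \neq j$ with $\mu_i \geq \mu_j$, the observation gives
\[
\{\mu_j,\, u-\mu_i\} = \{\mu_j+c,\, u-\mu_i-c\}.
\]
Hence $\mu_i+\mu_j+c = u$, that is, $\mu'_j = u-\mu_i$ for all $i \neq j$. Taking $j \equiv i+1 \pmod \ell$ shows that $\mu' = \mu^c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A11} T. Arakawa, Representation theory of $W$-algebras, II, Adv. Stud. Pure Math. 61 (2011), 51--90.

\bibitem{A15a} T. Arakawa, Associated varieties of modules over Kac-Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015), 11605--11666.

\bibitem{A15b} T. Arakawa, Rationality of $W$-algebras: principal nilpotent cases, Ann. of Math. 182 (2015), 565--604.

\bibitem{A16} T. Arakawa, Rationality of admissible affine vertex algebras in the category $\mathcal O$, Duke Math. J. 165 (2016), 67--93.

\bibitem{ABEY} T. Arakawa, I. Alarcon Blatt, J. van Ekeren and W. Yan, Characters and fusion rules of boundary $W$-algebras, arXiv:2509.09039.

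\bibitem{AE} T. Arakawa and J. van Ekeren, Rationality and fusion rules of exceptional $W$-algebras, J. Eur. Math. Soc. 25 (2023), 2763--2813.

\bibitem{AEM} T. Arakawa, J. van Ekeren and A. Moreau, Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras, Forum Math. Sigma 12 (2024).

\bibitem{AKM} T. Arakawa, T. Kuwabara and F. Malikov, Localization of affine $W$-algebras, Comm. Math. Phys. 335 (2015), 143--182.

\bibitem{BT} A. Baernstein and B. A. Taylor, Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space, Duke Math. J. 43 (1976), 245--268.

\bibitem{BDK} A. Barakat, A. De Sole and V. Kac, Poisson vertex algebras in the theory of Hamiltonian equations, Jpn. J. Math. 4 (2009), 141--252.

\bibitem{BMSSS} C. Beem, M. Martone, M. Sacchi, P. Singh and J. Stedman, Simplifying the type $A$ Argyres-Douglas landscape, arXiv:2311.12123.

\bibitem{BN} D. Butson and S. Nair, On the deformation theory of chiral quantizations, arXiv:2606.27341.

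\bibitem{CFLN} T. Creutzig, J. Fasquel, A. Linshaw and S. Nakatsuka, On the structure of $W$-algebras in type $A$, arXiv:2403.08212.

\bibitem{DSK} A. De Sole and V. Kac, Finite vs affine $W$-algebras, Jpn. J. Math. 1 (2006), 137--261.

\bibitem{vEN} J. van Ekeren and S. Nakatsuka, Some isomorphisms between exceptional $W$-algebras, arXiv:2408.08371.

\bibitem{EK} A. Elashvili and V. Kac, Classification of good gradings of simple Lie algebras, Amer. Math. Soc. Transl. Ser. 2, 213 (2005), 85--104.

\bibitem{GJ} N. Genra and T. Juillard, Reduction by stages for affine $W$-algebras, preprint (2025).

\bibitem{Juillard} T. Juillard, A decomposition theorem for minimal $W$-algebras in type $A$, arXiv:2611.13239.

\bibitem{KMP} V. Kac, P. M\"oseneder Frajria and P. Papi, Invariant Hermitian forms on vertex algebras, Commun. Contemp. Math. 24 (2022).

\bibitem{KRW} V. Kac, S.-S. Roan and M. Wakimoto, Quantum reduction for affine superalgebras, Comm. Math. Phys. 241 (2003), 307--342.

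\bibitem{KW04} V. Kac and M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, Adv. Math. 185 (2004), 400--458.

\bibitem{KW17} V. Kac and M. Wakimoto, A remark on boundary level admissible representations, C. R. Math. 355 (2017), 128--132.

\bibitem{Linshaw} A. Linshaw, Universal two-parameter $\mathcal W_\infty$-algebra and vertex algebras of type $\mathcal W(2,3,\ldots,N)$, Compos. Math. 157 (2021), 12--82.

\bibitem{Losev} I. Losev, Quantized symplectic actions and $W$-algebras, J. Amer. Math. Soc. 23 (2010), 35--59.

\bibitem{McRae} R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, arXiv:2108.01898.

\bibitem{Moriwaki} Y. Moriwaki, On classification of conformal vectors in vertex operator algebra and the vertex algebra automorphism group, J. Algebra 546 (2020).

\bibitem{NO} Y. Namikawa and Y. Odaka, Canonical torus action on symplectic singularities, preprint (2025).

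\bibitem{Premet} A. Premet, Enveloping algebras of Slodowy slices and the Joseph ideal, J. Eur. Math. Soc. 9 (2007), 487--543.

\bibitem{XY} D. Xie and W. Yan, 4d $\mathcal N=2$ SCFTs and lisse $W$-algebras, J. High Energy Phys. 04 (2021), 271.

\end{thebibliography}

\end{document}
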